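\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\one}{\mathbf{1}}
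\newcommand{\st}{\mathrm{st}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\T}{\mathrm{T}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Epsilon dichotomy for odd orthogonal pairs]{Epsilon dichotomy for odd orthogonal and metaplectic symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a $p$-adic field of any residual characteristic, we determine which tempered representations of $\SO_{2n+1}$ are distinguished by a form of $\mathrm{S}(\OO_n\times\OO_{n+1})$, and which tempered representations of $\Mp_{2n}$ are distinguished by the Siegel Levi subgroup. These pairs do not have multiplicity one, and they fall outside the conjectures of Sakellaridis and Venkatesh. They nevertheless obey an epsilon dichotomy: every discrete Vogan packet has exactly one distinguished member, whose character is given by the root numbers of the constituents of the parameter. Its multiplicity is the square root of the number of independent orthogonal periods of the transfer to $\GL_{2n}$. The proof combines a positivity argument for intertwining periods with an endoscopic factorization of multiplicities.
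\end{abstract}

\maketitle

\section{Introduction}

Root numbers decide distinction for the Gross--Prasad models \cite{W12} and for twisted linear models, where the last cuspidal cases were settled by Matringe \cite{Mat25} by means of intertwining periods. Both theories rely on multiplicity one. Much less is known for the symmetric pairs attached to a Chevalley involution, such as $(\GL_k,\OO_k)$ and $(\SO_{2n+1},\mathrm{S}(\OO_n\times\OO_{n+1}))$. Outside small rank they have large multiplicities and spherical roots of type N, so that the dual group formalism of \cite{SV} makes no prediction for them.

In this paper we solve the tempered distinction problem for the second of these pairs in every rank, and we show that root numbers govern it too.

Let $F$ be a finite extension of $\Q_p$, let $V$ be a quadratic space over $F$ of dimension $2n+1$ and discriminant $1$, and let $G=\SO(V)$. Let $\cX(G)$ be the set of orthogonal decompositions $x:V=V_1\oplus V_2$ with $\dim V_1=n$. The stabilizer of $x$ is $H_x=\mathrm{S}(\OO(V_1)\times\OO(V_2))$. Fix $e\in\{0,1\}$ and let $\xi_x(h)=\det(h|V_1)^e$. For a representation $\pi$ of $G$ of finite length we put
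\begin{equation}\label{eq:m}
m(\pi)=\sum_{x\in\cX(G)/G}\dim\Hom_{H_x}(\pi,\xi_x),
\end{equation}
and we call $\pi$ \emph{distinguished} if $m(\pi)\neq0$. The two values of $e$ together account for all linear forms invariant under $\SO(V_1)\times\SO(V_2)$. We also use \eqref{eq:m} for $G=\GL_k(F)$. In that case $\cX(G)$ is the set of nondegenerate symmetric forms on $F^k$, $H_x=\OO(x)$ and $\xi_x=\det^e$.

The irreducible tempered representations of the groups $\SO(V)$ are written $\pi(\phi,\chi)$. Here $\phi$ is a tempered L-parameter with values in $\Sp_{2n}(\C)$, and $\chi$ is a character of its component group. This group is a vector space over $\Z/2\Z$, with one basis element $\s_i$ for each irreducible symplectic constituent $\phi_i$ of $\phi$. We write $\Pi_\phi$ for the representation of $\GL_{2n}(F)$ with parameter $\phi$, and we set
\[
\e_e(\phi)=(-1)^{en}\epsilon(1/2,\phi,\psi)\in\{\pm1\}.
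\]
This sign is independent of the additive character $\psi$.

\begin{theorem}\label{thm:discrete}
Let $\pi=\pi(\phi,\chi)$ be a discrete series representation of $\SO(V)$, and let $\phi=\phi_1\oplus\dots\oplus\phi_r$ be the decomposition of $\phi$ into irreducible constituents. Then $\pi$ is distinguished if and only if
\[
\chi(\s_i)=\e_e(\phi_i),\qquad 1\le i\le r.
\]
In particular every discrete Vogan packet has exactly one distinguished member.
\end{theorem}

We prove this together with a multiplicity formula for all tempered representations.

\begin{theorem}\label{thm:tempered}
Let $\phi$ be a tempered parameter. If $\chi(\s_i)=\e_e(\phi_i)$ for every irreducible symplectic constituent $\phi_i$ of $\phi$, then
\[
m(\pi(\phi,\chi))=\sqrt{m(\Pi_\phi)}.
\]
For every other $\chi$ we have $m(\pi(\phi,\chi))=0$. Moreover $m(\Pi_\phi)\ne0$ if all irreducible constituents of $\phi$ are symplectic.
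\end{theorem}

When $p\ne2$, Zou \cite{Zou} proved for $e=0$ that $m(\tau)=4$ for every cuspidal representation $\tau$ of $\GL_k(F)$ whose central character is trivial at $-1$. For even $k$, the case $e=1$ follows by twisting. Since $m$ is multiplicative under induction (Proposition \ref{prop:rank}), we get the following.

\begin{corollary}
Assume $p\neq2$, and let $\phi$ be a discrete parameter with $r$ constituents which is trivial on Deligne's $\mathrm{SL}_2$. Then the distinguished member of its packet has multiplicity $2^r$.
\end{corollary}

Similarly, let $p\neq2$ and $e=0$. Wang and Zou \cite{WZ} proved that $m=(k+1)^2$ for the Steinberg representation of $\GL_k(F)$. Hence the Steinberg representation of $\SO(V)$ has multiplicity $0$ if $V$ is split, and $2n+1$ otherwise.

On the metaplectic group the sum over $x$ disappears. Let $\widetilde{\GL}_n$ be the inverse image of the Siegel Levi subgroup in $\Mp_{2n}(F)$, and let $\chi_\psi$ be its genuine character defined by the Weil index. We use the parametrization of Gan and Savin \cite{GS} relative to $\psi$.

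\begin{theorem}\label{thm:mp}
Let $\sigma$ be an irreducible genuine tempered representation of $\Mp_{2n}(F)$ with parameter $(\phi,\chi)$, and let $\eta$ be a unitary character of $F^\times$ with $\eta(-1)=(-1)^e$. Then
\[
\dim\Hom_{\widetilde{\GL}_n}(\sigma,\chi_\psi\cdot\eta\circ\det)=m(\pi(\phi,\chi)).
\]
In particular, for square-integrable $\sigma$ this space is nonzero if and only if $\chi(\s_i)=\e_e(\phi_i)$ for all $i$.
\end{theorem}

For $n=1$ the groups $H_x$ are the normalizers of the maximal tori in the inner forms of $\mathrm{PGL}_2$. Theorem \ref{thm:discrete} then comes down to the known sign with which they act on toric periods; see \cite{ALMSY} for that sign and its generalization to linear periods. In higher rank, Hakim and Murnaghan \cite{HM} express the multiplicities of tame cuspidal representations in terms of inducing data when $p\ne2$, and the Steinberg representation is studied in \cite{WZ,Sht}. We know of no earlier description, even a conjectural one, of the distinguished members of general packets for our pairs.

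\begin{remark}
Theorem \ref{thm:tempered} shows that $m(\Pi)$ is a perfect square for every tempered symplectic representation $\Pi$ of $\GL_{2n}(F)$, also when $p=2$. This fits \cite[Conjecture 1.1]{WZ}, which expresses $m(\Pi)$ through squares of Whittaker dimensions on a double cover. We do not evaluate $m(\Pi)$ further, nor do we determine how $m(\pi)$ is shared among the groups $H_x$.
\end{remark}

We now outline the proof. Let $\mu(\phi)$ be the sum of the multiplicities over the Vogan packet of $\phi$. The first step is an endoscopic identity: if $\phi=\phi^+\oplus\phi^-$ and $\s=(1,-1)$, then
\begin{equation}\label{eq:endo}
\sum_\chi\chi(\s)\,m(\pi(\phi,\chi))=\e_e(\phi^-)\,\mu(\phi^+)\,\mu(\phi^-).
\end{equation}
This use of endoscopy is modelled on \cite{W12}. We do not need an explicit geometric multiplicity formula of the kind conjectured in \cite{Wan}. It is enough to know that $m$ is a local functional on quasi-characters which stays bounded under dilations. We prove this in Section \ref{sec:qc} with techniques of Beuzart-Plessis \cite{BP18,BP20}. The root number enters through theta dichotomy.

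Equation \eqref{eq:endo} gives $\mu(\phi^+)\mu(\phi^-)\le\mu(\phi)$, and the dichotomy amounts to equality. This reduces to one statement: for a symplectic discrete series representation $\tau$, exactly one of the two constituents $\pi^\pm$ of $\tau\rtimes\one$ is distinguished. We prove it in Section \ref{sec:sign}. The intertwining operator and integration over the symmetric subgroup give Hermitian forms on $\tau[s]\rtimes\pi^\pm$ for $0<s<1/2$. These forms are semidefinite, and their signs are opposite. But they have a pole at $s=1/2$, and the sign of the residue is the same for $\pi^+$ and $\pi^-$. Following a sign along a complementary series is an idea of Lapid and Rallis \cite{LR}. To see that the pole exists, we transport a closed intertwining period across a point of irreducibility, as in the last section of \cite{Mat25}.

\section{Notation}\label{sec:not}

Let $\varpi$ be a uniformizer of $F$ and $q$ the residual cardinality. We identify algebraic groups with their groups of $F$-points, and write $\delta_S=|\det\Ad|$ for the modulus character of $S$. The letter $G$ denotes a product of groups $\SO(V)$ and $\GL_k(F)$. We define $\cX(G)$, $H_x$, $\xi_x$ and $m$ factor by factor. Levi subgroups of $G$ are of the same kind. For $x\in\cX(\SO(V))$ we let $\theta_x$ be the involution of $V$ equal to $-1$ on $V_1$ and to $1$ on $V_2$.

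Induction is normalized and written with $\times$ and $\rtimes$. We put $\tau[s]=\tau\otimes|\det|^s$, and $\one$ is the trivial representation of $\SO_1$. Tempered representations are unitary and of finite length. We write $\Theta_\pi$ for the character of $\pi$, $\Xi$ for Harish-Chandra's function, and $\varsigma\ge1$ for a logarithmic norm on $G$; see \cite{W03} for their properties. For semisimple $t$, we let $G_t$ be the connected centralizer and $D^G(t)=|\det(1-\Ad t)_{\fg/\fg_t}|$.

Put $\sgn(V)=1$ if $V$ is split and $\sgn(V)=-1$ otherwise. We use the classification of tempered representations due to Arthur \cite{Ar13} for split $V$, and in the form of \cite{Ish} for non-split $V$. The representation $\pi(\phi,\chi)$ belongs to the space with $\sgn(V)=\chi(-1)$. For any tempered parameter $\phi'$ of a general linear group,
\begin{equation}\label{eq:siegel}
\bigoplus_\chi\pi(\phi'\oplus\phi'^\vee,\chi)=\Pi_{\phi'}\rtimes\one.
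\end{equation}
The character identities are recalled in Section \ref{sec:endo}.

\section{Open intertwining periods}\label{sec:open}

Let $G$ be $\SO(V)$ or $\GL_k(F)$. We fix $x\in\cX(G)$ and drop it from $H_x$, $\xi_x$ and $\theta_x$. A nonzero subspace $Y$ is called \emph{special} if it is totally isotropic and $\theta$-stable in the first case, and totally isotropic for $x$ in the second. Choose a special subspace $Y^*$ dual to $Y$. Let $a_Y(t)\in H$ act by $t$ on $Y$, by $t^{-1}$ on $Y^*$, and trivially on $(Y+Y^*)^\perp$. Let $P_Y$ be the parabolic subgroup of $G$ in which $a_Y$ has nonnegative weights, and $U_Y$ its unipotent radical. Then
\begin{equation}\label{eq:kappa}
\delta_{P_Y}^{1/2}\delta_{P_Y\cap H}^{-1}(a_Y(t))=|t|^{\kappa(Y)},\qquad
\kappa(Y)=\begin{cases}\frac12 j+\frac12 d(d+1)&\text{if }G=\SO(V),\\ j&\text{if }G=\GL_k(F).\end{cases}
\end{equation}
Here $j=\dim Y$, $j_i=\dim Y\cap V_i$ and $d=j_1-j_2$. Indeed the exponents are respectively $\frac12j(2n-j)-j_1(n-j_1-1)-j_2(n-j_2)$ and $j(k-j)-j(k-j-1)$.

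Fix Witt bases of $V_1$ and $V_2$, or of $x$, and let $K_H$ be the stabilizer in $H$ of the corresponding maximal lattices. Call $Y$ \emph{standard} if it is spanned by initial segments of these bases, and put $b_Y=a_Y(\varpi^{-1})$. The Cartan decomposition reads
\begin{equation}\label{eq:cartan}
H=\bigsqcup_{Y_1\subsetneq\dots\subsetneq Y_l}\ \bigsqcup_{n_1,\dots,n_l\ge1}K_H\,b_{Y_1}^{n_1}\cdots b_{Y_l}^{n_l}\,K_H,
\end{equation}
where the flag is standard and possibly empty. The volume of a double coset is $\prod_i\delta_{P_{Y_i}\cap H}(b_{Y_i})^{n_i}$ times a constant depending only on the flag. Since $\kappa(Y)>0$, we have (compare \cite{GO})
\begin{equation}\label{eq:temp}
\int_H\Xi(h)\varsigma(h)^N\,dh<\infty\qquad\text{for all }N.
\end{equation}
For tempered $\pi$ we may therefore define the Hermitian form
\[
\cL_\pi(v,v')=\cL^x_\pi(v,v')=\int_H\xi(h)\langle\pi(h)v,v'\rangle\,dh .
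\]

Let $P=MU$ be a maximal parabolic subgroup of $G$, and let $\rho$ be a tempered representation of $M$. If $G=\SO(V)$, let $I(s)$ be induced from the twist of $\rho$ by $|\det|^s$ on the general linear factor, with $s$ real. If $G=\GL_k(F)$, we only consider $I(0)=\Ind_P^G\rho$.

The variety $P\backslash G$ consists of subspaces $X$, which are totally isotropic if $G=\SO(V)$, and $H$ has finitely many orbits on it. Each $X$ carries a symmetric form, namely $(u,\theta v)$ or the restriction of $x$. Its orbit is open exactly when this form is nondegenerate. In that case the splitting $V=X\oplus(X+\theta X)^\perp\oplus\theta X$, or $F^k=X\oplus X^\perp$, determines a point $y\in\cX(M)/M$. The stabilizer of $X$ is $H_y$, and $\xi$ restricts to $\xi_y$. When $x$ runs over $\cX(G)/G$ and $X$ over the open orbits, each $y$ occurs exactly once.

Let $I^\circ(s)$ be the space of sections supported on the open orbits $Pg_yH$. Its $(H,\xi)$-equivariant linear forms are the sums of open intertwining periods
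\[
f\mapsto\int_{H_y\backslash H}\ell(f(g_yh))\xi(h)\,dh,\qquad \ell\in\Hom_{H_y}(\rho,\xi_y).
\]
They form a space of dimension $r_x(\rho)=\sum_y\dim\Hom_{H_y}(\rho,\xi_y)$, the sum being over the open orbits of $H$.

\begin{lemma}\label{lm:boundary}
For $s\ge0$, restriction to $I^\circ(s)$ is injective on $\Hom_H(I(s),\xi)$.
\end{lemma}

\begin{proof}
We argue as in the geometric lemma \cite{Off}. Let $X$ be a point whose form has radical $R\ne0$, and let $H_X$ be its stabilizer. We may take $P$ to be the stabilizer of $X$ in $G$. We must show that the inducing representation has no nonzero linear form $\ell$ transforming under $H_X$ by $\delta_P^{-1/2}\delta_{H_X}\xi$.

Write $X=R\oplus X_0$. Suppose first that $G=\SO(V)$. Then $Y=R+\theta R$ is special and orthogonal to the nondegenerate space $X_0\oplus\theta X_0$. We may thus write
\[
V=Y\oplus X_0\oplus\theta X_0\oplus V_0\oplus Y^*,
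\]
so that $a_Y(t)\in H_X\subset P_Y$. Choose $M$ containing $a_Y(t)$, and let $Q=(M\cap P_Y)U$.

The weight one part of $\fu_Y\cap\fh$ consists of the $\theta$-equivariant maps $X_0\oplus\theta X_0\oplus V_0\to Y$. Such a map is arbitrary on $X_0$. It also induces an arbitrary map $V_0\to Y/R$, as one sees by taking $\varphi+\theta\varphi\theta$ with $\varphi:V_0\to\theta R$. This has two consequences. First, $H_X\cap U_Y$ maps onto $M\cap U_Y$, so $\ell$ factors through the Jacquet module for $M\cap P_Y$. Second, $\fu_Y\cap\fh$ maps onto $\fu_Y/(\fu_Y\cap\mathfrak p)=\Hom(X_0,Y/R)$. If $N$ is the dimension of this last space, then on $a_Y(t)$ we have
\[
\delta_Q=|t|^{-2N}\delta_{P_Y},\qquad\delta_{H_X}=|t|^{-N}\delta_{P_Y\cap H}.
\]
Thus $\delta_Q^{1/2}\delta_{H_X}^{-1}(a_Y(t))=|t|^{\kappa(Y)}$. By Casselman's criterion, the real exponents $\beta$ of $a_Y$ on the normalized Jacquet module of $\rho$ are nonnegative. A nonzero $\ell$ would force $\kappa(Y)+s\dim R+\beta=0$ for one of them, which is impossible.

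For $G=\GL_k(F)$ the same argument applies with $Y=R$ and $N=0$.
\end{proof}

There is an invariant sesquilinear pairing on $I(s)\times I(-s)$. Whenever the integral converges absolutely, we put
\[
\cL_s(f,f')=\int_H\xi(h)\langle h\cdot f,f'\rangle\,dh .
\]
For $f\in I^\circ(s)$ and $f'\in I^\circ(-s)$, we can compute the pairing on the open orbits. With suitable measures this gives
\begin{equation}\label{eq:open}
\cL_s(f,f')=\sum_y\int_{H_y\backslash H}\int_{H_y\backslash H}\xi(hh')\,\cL^y_\rho\big(f(g_yh),f'(g_yh')\big)\,dh\,dh'.
\end{equation}

\begin{proposition}\label{prop:rank}
Let $G$ be as in Section \ref{sec:not}.
\begin{enumerate}
\item For tempered $\pi$, the form $\cL^x_\pi$ is positive semidefinite, of rank $\dim\Hom_{H_x}(\pi,\xi_x)$.
\item If $\rho$ is a tempered representation of a Levi subgroup, then $m(\Ind\rho)=m(\rho)$. The rank of $\cL^x_{\Ind\rho}$ does not change when $\rho$ is twisted by a unitary unramified character.
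\item In the situation above, if $s\ge0$ and $\cL_s$ converges absolutely, then $\cL_s$ and its restriction to $I^\circ(s)\times I^\circ(-s)$ both have rank $r_x(\rho)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $G$ has one factor, and we argue by induction on its dimension.

Let $\pi$ be square-integrable. By Schur orthogonality, a diagonal matrix coefficient $\varphi$ is a positive multiple of $\varphi*\varphi^*$. Hence $\int_H\xi\varphi$ is a positive multiple of the integral of $|\int_H\xi(h)\varphi(hg)dh|^2$ over $g\in H\backslash G$ modulo the centre. This proves positivity. By \eqref{eq:temp} and \cite[Theorem 1.4]{Zh}, every linear form on $\pi$ invariant under the identity component of $H$ is obtained by integrating matrix coefficients. Decomposing under the component group gives the assertion on the rank.

Assume (1) for $\rho$. By \eqref{eq:open}, the restriction of $\cL_s$ to $I^\circ(s)\times I^\circ(-s)$ has rank $r_x(\rho)$, and it is positive semidefinite if $s=0$. By Lemma \ref{lm:boundary},
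\[
r_x(\rho)\le\operatorname{rank}\cL_s\le\dim\Hom_H(I(s),\xi)\le r_x(\rho).
\]
This proves (3). It also proves (1) for $I(0)$, hence for its direct summands, hence in general. Summing over $x$ gives $m(I(0))=m(\rho)$. Finally, unramified characters are trivial on the groups $H_y$, so (2) follows by induction in stages.
\end{proof}

\section{The sign of the intertwining operator}\label{sec:sign}

In this section $\tau$ is a discrete series representation of $\GL_k(F)$ with symplectic parameter. Thus $k$ is even, and $\tau$ is self-dual with trivial central character. We use the following facts.

\begin{itemize}
\item[(a)] The factor $L(s,\tau,\mathrm{sym}^2)$ has no pole on $[0,\infty)$ \cite{Hen}. Consequently $\tau\rtimes\one=\pi^+\oplus\pi^-$ has two irreducible constituents. The standard intertwining operator on $\tau[s]\rtimes\one$ is holomorphic at $s=0$, where it acts on $\pi^+$ and $\pi^-$ by opposite nonzero scalars \cite{Sha}. Moreover $\tau[s]\rtimes\one$ is irreducible for $0<s\le1/2$, because $L(1-2s,\tau,\mathrm{sym}^2)$ is finite there \cite{CS,Mui}.
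\item[(b)] The representation $\tau[s]\times\tau$ is irreducible for $0\le s<1$.
\item[(c)] The representation $\tau$ has a Shalika model \cite{Mat14}. Hence for every $z\in\C$ it has a nonzero linear form transforming under $\GL_{k/2}(F)\times\GL_{k/2}(F)$ by $|\det g_1/\det g_2|^z$. One takes the leading term of the zeta integrals of \cite{FJ}.
\end{itemize}

\begin{theorem}\label{thm:sign}
We have $m(\tau)\ne0$, and exactly one of $\pi^+$ and $\pi^-$ is distinguished.
\end{theorem}

We first work with any tempered representation $\pi$ of any $\SO(V)$, and a point $x:V=V_1\oplus V_2$ with stabilizer $H$. Let $X=F^k=X_1\oplus X_2$, where $X_1$ and $X_2$ are coordinate subspaces of dimension $k/2$. Put
\[
V'=X\oplus V\oplus X^*,\qquad V_i'=X_i\oplus V_i\oplus X_i^*.
\]
Let $H'$ be the stabilizer of $x':V'=V_1'\oplus V_2'$. We choose Witt bases beginning with the bases of the $X_i$, so that $X$ is standard. Let $P=MU$ be the stabilizer of $X$. Then $M\cap H'=S\times H$ with $S=\GL(X_1)\times\GL(X_2)$, and
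\begin{equation}\label{eq:modulus}
\delta_P^{1/2}\delta_{P\cap H'}^{-1}(g_1,g_2,h)=|\det g_1|.
\end{equation}
We write $K'=K_{H'}$ and $K'\cap M=K_S\times K_H$. A vector is called \emph{spherical} if it transforms by $\xi$ under the relevant one of these compact groups.

Let $w\in K'$ exchange the basis of $X$ with the dual basis of $X^*$, and act trivially on $V$. Let $\iota$ be a unitary involution of the space of $\tau$ such that $\iota\tau(g)\iota=\tau({}^tg^{-1})$. For $s>0$ define
\[
M_\pi(s):I(s)=\tau[s]\rtimes\pi\longrightarrow I(-s),\qquad M_\pi(s)f(g)=\int_U(\iota\otimes1)f(wug)\,du.
\]
The form $\langle f,M_\pi(s)f'\rangle=\int_{M\backslash \SO(V')}\langle f(g),(\iota\otimes1)f'(wg)\rangle\,dg$ is Hermitian, as the substitution $g\mapsto wg$ shows. Finally, define a sesquilinear form on $\tau$ by
\[
\Lambda(v,v')=(-1)^{ek/2}\int_{S/\varpi^{\Z}}\Big|\frac{\det g_2}{\det g_1}\Big|^{1/2}\langle\tau(g_1,g_2)\iota v,v'\rangle\,dg_1\,dg_2 .
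\]
This integral converges. Indeed, consider the ray contracting subspaces of $X_1$ and $X_2$ of dimensions $j_1$ and $j_2$, where $0<j_1+j_2<k$. Along it the modulus characters and the twist contribute the exponent $d(d-1)/2\ge0$, with $d=j_1-j_2$, and the exponents of $\tau$ are positive. Note that $\Lambda$ depends neither on $\pi$ nor on $x$.

\begin{proposition}\label{prop:residue}
The integral $\cL_s$ over $H'$ converges absolutely for $0\le s<1/2$. On flat sections it is rational in $q^{-s}$, with at most a simple pole at $s=1/2$. There is $C>0$ such that, for spherical $f$ and $f'$,
\begin{equation}\label{eq:residue}
\lim_{s\to1/2}\big(1-q^{k(s-1/2)}\big)\cL_s(f,f')=C\,(\Lambda\otimes\cL_\pi)\big(M_\pi(1/2)f(1),f'(1)\big).
\end{equation}
\end{proposition}

\begin{proof}
Consider one flag in \eqref{eq:cartan}. Let $J$ be a small compact open subgroup with an Iwahori decomposition for this flag, and let $e_J$ be the associated idempotent. For $Y$ in the flag put
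\[
E_Y(s)=\delta_{P_Y\cap H'}(b_Y)\,e_Jb_Ye_J\in\operatorname{End}(I(s)^J).
\]
These operators commute, and they are Laurent polynomials in $q^{-s}$. The contribution of the flag is a finite sum of matrix coefficients of $\prod_Y\sum_{N\ge1}E_Y(s)^N$.

By Casselman's theory, the invertible part of $e_Jb_Ye_J$ is given by the action of $b_Y$ on a Jacquet module of $I(s)$. Let $j=\dim Y$. By \eqref{eq:kappa} and the geometric lemma, the nonzero eigenvalues of $E_Y(s)$ have absolute value $q^{-\alpha}$, where
\[
\alpha=\tfrac12j+\tfrac12d(d+1)+s(i_1-i_2)+\beta .
\]
Here $i_1$ and $i_2$ are the sizes of the blocks of $\GL_j$ that come from $\tau[s]$ and from $\tau^\vee[-s]$, so $i_1+i_2\le\min(j,k)$. We have $\beta\ge0$ by temperedness. Since $\tau$ is square-integrable, $\beta>0$ if $0<i_2<k$.

Hence $\alpha>0$ for $0\le s<1/2$. At $s=1/2$, the equality $\alpha=0$ forces $i_2=j=k$ and $d\in\{0,-1\}$. As $k$ is even, $d=0$ and $Y=X$. The corresponding part of the Jacquet module is $\tau^\vee[-s]\otimes\pi$, on which $E_X(s)$ is the scalar $q^{k(s-1/2)}$. This proves the first two assertions.

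It also shows how to compute the limit in \eqref{eq:residue}. We keep only the flags containing $X$, set $s=1/2$, and replace $\sum_NE_X^N$ by the projector $\lim_NE_X^N$. The double cosets of these flags, taken modulo powers of $b_X$, correspond bijectively to the double cosets of $K_S\times K_H$ in $(S/\varpi^\Z)\times H$. For such a representative $b$,
\[
\vol(K'bK')=C_1\,\delta_{P\cap H'}(b)\vol\big((K_S\times K_H)b(K_S\times K_H)\big)
\]
with $C_1>0$ fixed. Langlands' limit formula gives, with $C_2>0$,
\[
\lim_{N\to\infty}\big(\delta_P^{1/2}|\det|^{-1/2}\big)(bb_X^N)\,\langle bb_X^N\cdot f,f'\rangle=C_2\Big\langle(\tau\otimes\pi)(b)\int_{\bar U}f(\bar u)\,d\bar u,\ f'(1)\Big\rangle .
\]
Finally $\int_{\bar U}f=(\iota\otimes1)M_\pi(1/2)f(w)=(-1)^{ek/2}(\iota\otimes1)M_\pi(1/2)f(1)$, because $f$ is spherical and $w\in K'$. Together with \eqref{eq:modulus}, these formulas give \eqref{eq:residue}.
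\end{proof}

\begin{lemma}\label{lm:pole}
Assume that $\Hom_H(\pi,\xi)\ne0$ and that $M_\pi(1/2)$ is bijective. Then $r=r_{x'}(\tau\otimes\pi)$ is positive, and $\Lambda$ is not identically zero on $K_S$-fixed vectors.
\end{lemma}

\begin{proof}
The orbit $PH'$ is closed. By (c) and \eqref{eq:modulus}, integration over $(P\cap H')\backslash H'$ defines a nonzero closed intertwining period on $I(-1/2)$. It vanishes on $I^\circ(-1/2)$. Since $I(-1/2)\simeq I(1/2)$, Lemma \ref{lm:boundary} gives
\[
1\le\dim\Hom_{H'}(I(-1/2),\xi)\le r .
\]
Suppose that $\Lambda$ vanishes on $K_S$-fixed vectors. The form $\cL_s$ is determined by its values on spherical vectors, so by \eqref{eq:residue} it is regular at $s=1/2$. Its value there is equivariant and still satisfies \eqref{eq:open}. It therefore provides $r$ equivariant forms on $I(-1/2)$ which are linearly independent on $I^\circ(-1/2)$. With the closed period we obtain $r+1$ independent forms, a contradiction.
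\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sign}]
By (a), Lemma \ref{lm:pole} applies to $\pi=\one$. Hence $m(\tau)\ge r>0$. By Proposition \ref{prop:rank}, $m(\pi^+)+m(\pi^-)=m(\tau)$, so at least one constituent is distinguished.

Now let $\pi=\tau\rtimes\one$. Up to a constant and a power of $q^s$, the operator $M_\pi(s)$ is the composite of the three rank one operators
\[
\tau[s]\times\tau\rtimes\one\to\tau\times\tau[s]\rtimes\one\to\tau\times\tau[-s]\rtimes\one\to\tau[-s]\times\tau\rtimes\one .
\]
By (a) and (b) it is bijective for $0<s\le1/2$. The first and third operators have simple poles at $s=0$, and their residues are scalars because $\tau\times\tau$ is irreducible. By (a) there is thus $c\ne0$ such that
\[
\lim_{s\to0}s^2M_{\pi^\pm}(s)=\pm c .
\]

Suppose that both $\pi^+$ and $\pi^-$ are distinguished, with respect to points $x^+$ and $x^-$. For each sign, consider on $\tau[s]\rtimes\pi^\pm$ the form
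\[
B_s^\pm(f,f')=s^2\cL_s\big(f,M_{\pi^\pm}(s)f'\big),\qquad0\le s<1/2 .
\]
In the compact picture this is a continuous family of Hermitian forms. By Proposition \ref{prop:rank}(3) and Lemma \ref{lm:pole}, its rank is finite, constant and positive. So its signature is constant. We have $B_0^\pm=\pm\bar c\,\cL_0$, and $\cL_0$ is positive semidefinite. Hence $c$ is real, and $\pm cB_s^\pm$ is positive semidefinite for all $s<1/2$.

Letting $s$ tend to $1/2$, we obtain from \eqref{eq:residue} that
\[
\pm c\,(\Lambda\otimes\cL_{\pi^\pm})(u,u)\ge0
\]
whenever $u=M_{\pi^\pm}(1/2)f(1)$ with $f$ spherical. Every spherical $u\in\tau\otimes\pi^\pm$ is of this form, because $M_{\pi^\pm}(1/2)$ and restriction to the closed orbit are both surjective. Take $u=v\otimes v^\pm$, where $v$ is fixed by $K_S$ and $\cL_{\pi^\pm}(v^\pm,v^\pm)>0$. We get both $c\Lambda(v,v)\ge0$ and $-c\Lambda(v,v)\ge0$. By polarization, $\Lambda$ vanishes on $K_S$-fixed vectors. This contradicts Lemma \ref{lm:pole}.
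\end{proof}

\section{The multiplicity of a quasi-character}\label{sec:qc}

A \emph{quasi-character} of $G$ is an invariant function $\Theta$ on the regular semisimple set with the following property. For each semisimple $t$, the function $Y\mapsto\Theta(t\exp Y)$ agrees near $0\in\fg_t$ with a linear combination of Fourier transforms of nilpotent orbital integrals. Characters are quasi-characters. Let $\Omega$ be the open and closed set of elements whose eigenvalues are units, and let $\cQ(G)$ be the space of quasi-characters supported in $\Omega$. We call $t$ \emph{elliptic} if $G_t$ lies in no proper Levi subgroup.

A function $f\in C_c^\infty(G)$ is \emph{strongly cuspidal} if $\int_Uf(up)\,du=0$ for all proper parabolic subgroups $P=MU$ and all $p\in P$. Its weighted orbital integrals define a quasi-character $\Theta_f$. The same notions exist on Lie algebras. We recall two results from \cite[Sections 5--6]{W10a} and \cite[Sections 5.5--5.7]{BP20}.

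\begin{itemize}
\item[(Q1)] The function $\Theta_f$ is a finite sum of integrals $\int\alpha(\chi)\Theta_{\Ind(\rho\otimes\chi)}\,d\chi$. Here $\rho$ is a tempered representation of a Levi subgroup, $\chi$ runs over the unitary unramified characters of that subgroup, and $\alpha$ is bounded. If $G$ is semisimple, then for every Harish-Chandra Schwartz function $\varphi$,
\[
\int_G\int_Gf(y^{-1}gy)\varphi(g)\,dg\,dy=\int_G\Theta_f(g)\varphi(g)\,dg .
\]
\item[(Q2)] Let $t$ be elliptic, with centralizer $Z$. Let $\omega\subset\fg_t$ be a small open and closed $Z$-invariant neighbourhood of $0$, and let $\cU$ be the set of conjugates of $t\exp\omega$. Each strongly cuspidal $f\in C_c^\infty(\omega)$ has a strongly cuspidal lift $\tilde f\in C_c^\infty(\cU)$ such that
\[
\tilde f(g^{-1}t\exp(Y)g)=\alpha(g)f(z_g^{-1}Yz_g),\qquad
\Theta_{\tilde f}(t\exp Y)=\sum_{z\in Z/G_t}\Theta_f(z^{-1}Yz).
\]
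Here $z_g\in Z$, and $\alpha\in C_c^\infty(Z\backslash G)$ has integral $1$. Every quasi-character supported in $\cU$ is of the form $\Theta_{\tilde f}$.
\end{itemize}

\begin{proposition}\label{prop:qc}
There is a unique linear form $m$ on $\cQ(G)$ such that $m(1_\Omega\Theta_\pi)=m(\pi)$ for all tempered $\pi$. It is compatible with products of groups and with parabolic induction. If $G$ is semisimple, and $f$ is strongly cuspidal and supported in $\Omega$, then
\begin{equation}\label{eq:trace}
m(\Theta_f)=\sum_{x\in\cX(G)/G}\int_{H_x\backslash G}\int_{H_x}\xi_x(h)f(y^{-1}hy)\,dh\,dy .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Uniqueness.} We show by induction on $\dim G$ that the functions $1_\Omega\Theta_\pi$ span $\cQ(G)$. By a partition of unity, it suffices to treat a quasi-character supported near the class of one semisimple element $t$. If $t$ is not elliptic, it is induced from a proper Levi subgroup. If $t$ is elliptic, we use (Q2) and (Q1), noting that $1_\Omega\Theta_{\Ind(\rho\otimes\chi)}$ does not depend on $\chi$. Once existence is proved, the two compatibilities follow from this and Proposition \ref{prop:rank}.

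\emph{Existence.} Fix $x$, and fix finitely many families $\pi=\Ind(\rho\otimes\chi)$ with $\rho$ square-integrable. View $\cL_\pi$ as an operator from $\pi$ to its space of distribution vectors. Its rank is constant in each family. By compactness there is a compact open subgroup $J$ such that $A_\pi=e_J\cL_\pi e_J$ has the same rank as $\cL_\pi$ throughout these families. Let $A_\pi^+$ be the inverse of $A_\pi$ on its image, and $0$ on its kernel. Then
\[
\cL_\pi A_\pi^+\cL_\pi=\cL_\pi,\qquad\tr(\cL_\pi A_\pi^+)=\operatorname{rank}\cL_\pi .
\]
By \eqref{eq:temp}, $A_\pi$ is smooth in $\chi$. Since its rank is constant, so is $A_\pi^+$. Both commute with the unitary intertwining operators. The Plancherel theorem \cite{W03} now provides $J$-biinvariant Schwartz functions $b$ and $c$ with $\pi(b)=A_\pi^+$ and $\pi(c)=A_\pi A_\pi^+$ on these families, and with $\pi(b)=\pi(c)=0$ on all others.

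Let $c_M$ be the constant term of $c$ on a Levi subgroup $M$. Its tempered traces are invariant under unitary unramified twists $\chi$. So $(1-\chi)c_M$ has zero tempered traces, and hence zero regular orbital integrals \cite{Ar94}. A regular semisimple $\gamma\notin\Omega$ lies in some $M$ which has such a character with $\chi(\gamma)\ne1$. The regular orbital integrals of $c$ therefore vanish outside $\Omega$. For every constituent $\pi$ of our families we obtain
\[
\dim\Hom_{H_x}(\pi,\xi_x)=\tr\pi(c)=\int_\Omega\Theta_\pi(g)c(g)\,dg .
\]
Thus every linear relation among the $1_\Omega\Theta_\pi$ is satisfied by the numbers $m(\pi)$.

\emph{Proof of \eqref{eq:trace}.} We follow the method of \cite[Chapter 9]{BP20}. Fix $x$. Choose the families so that they contain the spectral support of $f$ and the contragredients of the representations in (Q1). Put $K(y,y')=\int_Gf(y^{-1}gy')b(g^{-1})\,dg$. The Plancherel formula, the identity $\cL_\pi A_\pi^+\cL_\pi=\cL_\pi$ and \eqref{eq:temp} give
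\[
\int_H\xi(h)f(y^{-1}hy)\,dh=\int_H\int_H\xi(h_1h_2)K(h_1y,h_2y)\,dh_1\,dh_2 .
\]
So the term of $x$ in \eqref{eq:trace} equals
\begin{equation}\label{eq:double}
\int_H\int_G\xi(h)K(y,hy)\,dy\,dh,\qquad K(y,hy)=\int_Gf(y^{-1}gy)b(hg^{-1})\,dg,
\end{equation}
provided that this double integral converges absolutely. By (Q1), the inner integral is $\int_G\Theta_f(g)b(hg^{-1})\,dg$. With $\Theta_\pi$ in place of $\Theta_f$, this expression is $\tr(\pi^\vee(h^{-1})A^+_{\pi^\vee})$. Its integral against $\xi$ is the rank of $\cL_{\pi^\vee}$, which equals that of $\cL_\pi$ by complex conjugation. In view of (Q1), this proves \eqref{eq:trace}.

It remains to check convergence. We claim that there is $C$ such that
\begin{equation}\label{eq:cusp}
\int_Jf(y^{-1}jgy)\,dj=0\qquad\text{if }\varsigma(y)>C\varsigma(g).
\end{equation}
By the Cartan decomposition we may assume that $y$ lies in a fixed maximal split torus. There is then a maximal parabolic subgroup $P=MU$ such that $\Ad(y^{-1})$ expands $U$, and contracts $\bar U$, by a factor whose logarithm is large compared with $\varsigma(g)$. Suppose that $\gamma=y^{-1}jgy$ lies in the support of $f$. Then $\gamma$ is very close to a bounded element $p\in P$, so $f(u\gamma)=f(up)$ for all $u\in U$. The group $y^{-1}(U\cap J)y$ contains the support of $u\mapsto f(up)$. By strong cuspidality, the coset $(U\cap J)j$ contributes $0$. This proves \eqref{eq:cusp}.

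The function $g\mapsto b(hg^{-1})$ is left $J$-invariant, and $\varsigma(g)\ll\varsigma(h)\varsigma(hg^{-1})$. So for every $N$, \eqref{eq:cusp} gives
\[
|K(y,hy)|\ll\frac{\varsigma(h)^N}{\varsigma(y)^N}\int_G|f(g)|\,\Xi(hyg^{-1}y^{-1})\,dg\ll\frac{\varsigma(h)^N}{\varsigma(y)^N}\,\Xi(hy)\Xi(y).
\]
The last step uses that the average of $\Xi(g_1kg_2)$ over a special maximal compact subgroup is $\Xi(g_1)\Xi(g_2)$. For large $N$, the same identity bounds the integral over $y$ by a multiple of $\Xi(h)\varsigma(h)^N$. We conclude by \eqref{eq:temp}.
\end{proof}

Now let $G$ be semisimple, and let $t\in\Omega$, $Z$, $\omega$ and $\cU$ be as in (Q2). Suppose that $\fg_t=\fz\oplus\fg'$ is a $Z$-stable decomposition with $\fz$ central. For $\lambda\in F^{\times2}$ with $|\lambda|\le1$, let $d_\lambda$ act by $1$ on $\fz$ and by $\lambda$ on $\fg'$. We take $\omega$ stable under these maps. If $\Theta\in\cQ(G)$ is supported in $\cU$, define $\Theta^\lambda\in\cQ(G)$, supported on the conjugates of $t\exp(d_\lambda\omega)$, by
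\[
\big((D^G)^{1/2}\Theta^\lambda\big)(t\exp d_\lambda Y)=\big((D^G)^{1/2}\Theta\big)(t\exp Y),\qquad Y\in\omega .
\]
Let $\cX^t$ be the set of $x\in\cX(G)$ such that $t\in H_x$.

\begin{proposition}\label{prop:local}
Let $\Theta=\Theta_{\tilde f}$ be as in (Q2). Then
\begin{equation}\label{eq:local}
m(\Theta)=\sum_{x\in\cX^t/Z}\xi_x(t)D^{H_x}(t)\int_{(Z\cap H_x)\backslash Z}\int_{\fg_t\cap\fh_x}f(z^{-1}Yz)\,dY\,dz .
\end{equation}
Moreover $m(\Theta^\lambda)$ stays bounded as $\lambda\to0$.
\end{proposition}

\begin{proof}
We first show that the inner integral has compact support in $z$. Let $\theta$ be the involution of $G_t$ defined by $x$. By the polar decomposition \cite{BO}, it suffices to let $z$ go to infinity in a $\theta$-split torus. Since $t$ is elliptic, there is then a proper parabolic subgroup $MU$ of $G_t$, opposite to its image under $\theta$, such that $\Ad(z^{-1})$ strongly contracts $\theta\fu$. We have
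\[
\Ad(z^{-1})\fg_t^\theta=\Ad(z^{-1})\mathfrak m^\theta\oplus\{N+\Ad(z^{-2})\theta N:N\in\fu\}.
\]
On the support of $f$ the component $N$ is bounded, so the term $\Ad(z^{-2})\theta N$ may be dropped. The integral over $\fu$ then vanishes by strong cuspidality.

An element of $\cU$ determines the conjugate of $t$ to which it is close. Hence $\cU\cap H_x$ is a disjoint union of invariant neighbourhoods of the $H_x$-classes contained in the $G$-class of $t$. As $x$ varies, these classes are indexed by $\cX^t/Z$. Apply the change of variables $(h,Y)\mapsto h^{-1}t\exp(Y)h$, whose Jacobian is $D^{H_x}(t)$, in \eqref{eq:trace}. We get
\[
m(\Theta)=\sum_{x\in\cX^t/Z}\xi_x(t)D^{H_x}(t)\int_{(Z\cap H_x)\backslash G}\int_{\omega\cap\fh_x}\tilde f(g^{-1}t\exp(Y)g)\,dY\,dg .
\]
By (Q2) this is \eqref{eq:local}. The compact support just proved justifies the interchange of integrals.

Let $\nu$ be the number of positive roots of $\fg_t$. Then $\Theta^\lambda$ corresponds to $|\lambda|^{-\nu}f\circ d_\lambda^{-1}$. The involution $\theta$ is conjugation by an element of $Z$, so it preserves $\fz$ and $\fg'$. The term of $x$ in \eqref{eq:local} is therefore multiplied by $|\lambda|^{\dim\fg'^\theta-\nu}$. The fixed algebra of an involution of $[\fg_t,\fg_t]$ has dimension at least $\nu$, so this factor is at most $1$.
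\end{proof}

\section{Endoscopic factorization}\label{sec:endo}

Let $G_a$ be the split group $\SO_{2a+1}$, and let $\cQ^{\st}$ denote the stable elements of $\cQ$. Let $G^!=G_a\times G_b$ and $G=\SO(V)$, with $\dim V=2(a+b)+1$. The transfer of a stable function $\Theta$ on $G^!$ is defined by
\[
D^G(\gamma)^{1/2}\,\T_V\Theta(\gamma)=\sgn(V)\sum_{\gamma^!}\Delta(\gamma^!,\gamma)D^{G^!}(\gamma^!)^{1/2}\Theta(\gamma^!).
\]
The sum is over the stable classes $\gamma^!=(\gamma^+,\gamma^-)$ whose eigenvalues other than $1$ are those of $\gamma$. The factor $\Delta$ is the normalized transfer factor for the element $\s=(1,-1)$ of $\Sp_{2a}(\C)\times\Sp_{2b}(\C)$, without the term $\Delta_{IV}$. Let $\Theta_\phi$ be the stable character of a parameter $\phi$. We use four properties of the transfer.

\begin{itemize}
\item[(T1)] If $\phi=\phi^+\oplus\phi^-$, then $\T_V(\Theta_{\phi^+}\otimes\Theta_{\phi^-})=\sum\chi(\s)\Theta_{\pi(\phi,\chi)}$, where $\chi$ runs over the characters with $\chi(-1)=\sgn(V)$ \cite{Ar13,Ish}.
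\item[(T2)] Transfer commutes with parabolic induction. It is zero on functions induced from a Levi subgroup which does not transfer to $G$.
\item[(T3)] Let $W\subset V$ be a nondegenerate $\gamma$-stable subspace without fixed vectors. Write $F[\gamma|_W]=\prod E_i$, where each $E_i$ is a quadratic \'etale algebra over the field $F_i$ of its self-adjoint elements. Multiply the form on $W$ by $(c_i)\in\prod F_i^\times$. This changes $(V,\gamma)$ into another pair matching $\gamma^!$. It multiplies $\sgn(V)\Delta(\gamma^!,\gamma)$ by $\prod\eta_{E_i/F_i}(c_i)$, the product of the norm residue characters over the factors belonging to $\gamma^+$. Indeed $\sgn(V)$ changes by the product over all factors, and $\Delta$ by the product over those belonging to $\gamma^-$ \cite{W10b}.
\item[(T4)] Near a pair of matching semisimple elements $(t^!,t)$, the factor $\Delta$ is a constant multiple of the transfer factor for the Lie algebras of their centralizers \cite{LS}. The latter is invariant under translation by the centre of $\fg_t$ and under scaling by $F^{\times2}$.
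\end{itemize}

On Lie algebras, transfer preserves support in the nilpotent cone, and it commutes with the Fourier transform up to a constant \cite{W97,Ngo}. So (T4) shows that $\T_V$ maps $\cQ^{\st}(G^!)$ to $\cQ(G)$. We may thus define the linear form
\[
\mu_{a,b}=\sum_Vm\circ\T_V\qquad\text{on }\cQ^{\st}(G^!)=\cQ^{\st}(G_a)\otimes\cQ^{\st}(G_b).
\]

\begin{theorem}\label{thm:factor}
We have $\mu_{a,b}=\mu_{a,0}\otimes\mu_{0,b}$.
\end{theorem}

\begin{proof}
There is nothing to prove if $ab=0$. We assume $a,b>0$, argue by induction on $a+b$, and let $\cE$ be the difference of the two sides.

The stable class of a semisimple element $t^!=(t^+,t^-)$ is determined by the characteristic polynomials of $t^\pm$ and the discriminants of their $(-1)$-eigenspaces. It has a basis of open and closed stably invariant neighbourhoods, and $\cQ^{\st}(G^!)$ is preserved by multiplication by their characteristic functions. So $\cE$ has a support, which is a closed set of stable semisimple classes in $\Omega$. By a partition of unity, $\cE(\Theta)=0$ whenever $\Theta$ vanishes near this support. We show that the support is empty.

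\smallskip
\emph{Step 1. The form $\cE$ vanishes on stable quasi-characters induced from proper Levi subgroups.} Suppose that $\Theta$ is induced from $\Theta'\otimes\Theta''$ on $\GL_k\times(G_{a-k}\times G_b)$. By (T2) and Proposition \ref{prop:qc},
\[
\cE(\Theta)=m(\Theta')\,(\mu_{a-k,b}-\mu_{a-k,0}\otimes\mu_{0,b})(\Theta'')=0 .
\]
The other factor is treated in the same way.

If $t^!$ is not elliptic, let $L$ be the centralizer of the split centre of $G^!_{t^!}$. A stable quasi-character supported near $t^!$ is a constant multiple of the one induced from its restriction to a stable neighbourhood of $t^!$ in $L$. So the support consists of elliptic classes. For such a class, every eigenvalue is Galois conjugate to its inverse, and neither $(-1)$-eigenspace is a hyperbolic plane. Hence the matching elements $t\in\SO(V)$ are elliptic too.

\smallskip
\emph{Step 2. If the connected centralizer of $t^+$ is a torus, then $t^!$ is not in the support.} We may assume that $t^!$ is elliptic. Since $a>0$, there are two cases.
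\begin{itemize}
\item The element $t^+$ has a simple eigenvalue $\zeta\ne\pm1$. We put $E=F(\zeta)$ and $E_0=F(\zeta+\zeta^{-1})$.
\item The $(-1)$-eigenspace of $t^+$ is an anisotropic plane. We let $E$ be its splitting field, and put $E_0=F$ and $\zeta=-1$.
\end{itemize}
In both cases $E/E_0$ is a quadratic field extension. Choose $c\in E_0^\times$ which is not a norm from $E$.

Consider the finite set of isomorphism classes of pairs $(V,t)$ such that $t$ matches $t^!$. Let $W\subset V$ be the kernel of the minimal polynomial of $\zeta$ evaluated at $t$. Multiplying the form on $W$ by $c$ defines a permutation of this set. It changes neither the group $Z\subset\GL(V)$ nor the set $\cX^t$. Nor does it change the numbers $\xi_x(t)$ and $D^{H_x}(t)$. So the right side of \eqref{eq:local} is the same functional of $f$ for the two pairs.

Let $\Theta$ be supported near $t^!$. If $\gamma$ is near $t$ and $\gamma^!$ contributes to $\T_V\Theta(\gamma)$, then exactly one factor of $F[\gamma|_W]$ belongs to $\gamma^+$, and this factor is $E/E_0$. By (T3), the function $Y\mapsto\T_V\Theta(t\exp Y)$ changes sign under our permutation. Hence $\mu_{a,b}(\Theta)=-\mu_{a,b}(\Theta)=0$. The same argument with $b=0$ shows that $\mu_{a,0}$ vanishes near $t^+$. Thus $\cE(\Theta)=0$.

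\smallskip
\emph{Step 3. Conclusion.} Suppose that the support is not empty. Choose $t^!$ in it such that $t^+\oplus t^-$ has as many distinct eigenvalues as possible. Write $\fg^!_{t^!}=\fz\oplus\fg'$. Here $\fz$ consists of the elements acting by a scalar on each eigenspace of $t^+\oplus t^-$ over $\bar F$, and $\fg'$ consists of those with trace zero on each eigenspace. The same definition decomposes $\fg_t$ for every matching $t$, with the same $\fz$.

A semisimple element close to $t^!$ has strictly more distinct eigenvalues than $t^!$, unless it is stably conjugate to an element of $t^!\exp\fz$. So near $t^!$ the support is contained in $t^!\exp\fz$.

Choose $\Theta$, supported in a small stable neighbourhood $\cU$ of $t^!$, with $\cE(\Theta)\ne0$. We may shrink $\cU$ in the direction of $\fg'$. We may also cut it along the cosets of a small lattice of $\fz$, and move $t^!$ inside the support. In this way we arrange that $\Theta$ equals its germ expansion on $\cU$. Thus $\Theta=\sum_{j\ge0}\Theta_j$, a finite sum of stable quasi-characters supported in $\cU$. On $\cU$, the function $(D^{G^!})^{1/2}\Theta_j$ is invariant under central translations and homogeneous of degree $j$. The term $\Theta_0$ is the contribution of the regular nilpotent orbits.

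The dilate $\Theta^\lambda$ agrees with $\sum_j|\lambda|^{-j}\Theta_j$ near the support of $\cE$. Therefore
\[
\cE(\Theta^\lambda)=\sum_{j\ge0}|\lambda|^{-j}\cE(\Theta_j).
\]
By (T4), dilation commutes with $\T_V$. It also commutes with the transfers defining $\mu_{a,0}\otimes\mu_{0,b}$, whose transfer factors are constant. Apply Proposition \ref{prop:local} to the groups $\SO(V)$ and to the inner forms of $G^!$. It shows that $\cE(\Theta^\lambda)$ is bounded as $\lambda\to0$. Hence $\cE(\Theta_j)=0$ for $j>0$.

It remains to treat $\Theta_0$. Choose $t^!$ in its stable class so that $G^!_{t^!}$ is quasi-split, and let $T$ be a maximal torus of a Borel subgroup of this centralizer. The adjoint group permutes the regular nilpotent orbits transitively, so by stability they all have the same coefficient in $\Theta_0$. The sum of their Fourier transforms is induced from a constant function on $\operatorname{Lie}T$. Thus on $\cU$ the function $(D^{G^!})^{1/2}\Theta_0$ is constant on the stable classes meeting $T$ near $t^!$, and zero elsewhere.

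By Step 2 the group $G^!_{t^!}$ is not a torus, so $T$ is isotropic. The centralizer $L$ of its split part is a proper Levi subgroup of $G^!$, and $L_{t^!}=T$. It follows that $\Theta_0$ is a multiple of the quasi-character induced from the characteristic function of a stable neighbourhood of $t^!$ in $L$. By Step 1, $\cE(\Theta_0)=0$. So $\cE(\Theta)=0$, a contradiction.
\end{proof}

\section{Proof of the epsilon dichotomy}\label{sec:proof}

\subsection{The central sign}

Let $\pi=\pi(\phi,\chi)$ be a representation of $\SO(V)$. By \cite[Theorem 1.4]{GS}, exactly one extension of $\pi$ to $\OO(V)=\SO(V)\times\{\pm1\}$ has a nonzero theta lift to $\Mp_{2n}(F)$. It is the one on which $-1$ acts by $\sgn(V)\epsilon(1/2,\phi,\psi)$. See \cite{AG} for the formulation in terms of parameters.

\begin{lemma}\label{lm:theta}
If $\pi$ is distinguished, then the extension $\tilde\pi$ with $\tilde\pi(-1)=(-1)^{en}$ has a nonzero theta lift to $\Mp_{2n}(F)$. Consequently $\chi(-1)=\e_e(\phi)$.
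\end{lemma}

\begin{proof}
An $(H_x,\xi_x)$-equivariant linear form on $\tilde\pi$ transforms under $\OO(V_1)\times\OO(V_2)=H_x\times\{\pm1\}$ by $\det^e\otimes1$. In particular it is $\OO(V_2)$-invariant. So $\tilde\pi\simeq\tilde\pi^\vee$ is a quotient of $C_c^\infty(\OO(V)/\OO(V_2))$. This space is a quotient of the Weil representation $C_c^\infty(V^n)$, by restriction to the closed orbit of a basis of $V_1$.
\end{proof}

Recall that $\mu(\phi)=\sum_\chi m(\pi(\phi,\chi))$. By (T1) and Lemma \ref{lm:theta},
\[
\mu_{a,0}(1_\Omega\Theta_{\phi^+})=\mu(\phi^+),\qquad\mu_{0,b}(1_\Omega\Theta_{\phi^-})=\e_e(\phi^-)\mu(\phi^-).
\]
So Theorem \ref{thm:factor} gives \eqref{eq:endo} for all tempered symplectic $\phi^+$ and $\phi^-$. Taking absolute values, we get
\begin{equation}\label{eq:super}
\mu(\phi^+)\mu(\phi^-)\le\mu(\phi^+\oplus\phi^-).
\end{equation}

\subsection{The multiplicity formula}

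\begin{proof}[Proof of Theorems \ref{thm:discrete} and \ref{thm:tempered}]
By \eqref{eq:siegel} and Proposition \ref{prop:rank}, every tempered parameter $\phi'$ of a general linear group satisfies
\begin{equation}\label{eq:mudouble}
\mu(\phi'\oplus\phi'^\vee)=m(\Pi_{\phi'})=m(\Pi_{\phi'}^\vee).
\end{equation}

Let $\phi_i$ be irreducible and symplectic, and put $\tau=\Pi_{\phi_i}$. The packet of $\phi_i\oplus\phi_i$ consists of the representations $\pi^\pm$ of Section \ref{sec:sign}, and $\s$ generates its component group. Hence \eqref{eq:endo} and Theorem \ref{thm:sign} give
\begin{equation}\label{eq:irr}
\mu(\phi_i)^2=|m(\pi^+)-m(\pi^-)|=m(\pi^+)+m(\pi^-)=m(\Pi_{\phi_i})\ne0 .
\end{equation}

Now write a general parameter as $\phi=\phi_1\oplus\dots\oplus\phi_r\oplus\phi'\oplus\phi'^\vee$. Here the $\phi_i$ are irreducible and symplectic, possibly with repetitions, and $\phi'$ has no symplectic constituent. By \eqref{eq:super}, \eqref{eq:mudouble}, \eqref{eq:irr} and Proposition \ref{prop:rank},
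\[
m(\Pi_\phi)=\mu(\phi'\oplus\phi'^\vee)^2\prod_{i=1}^r\mu(\phi_i)^2\le\mu(\phi)^2\le\mu(\phi\oplus\phi)=m(\Pi_\phi).
\]
Hence $\mu(\phi)=\sqrt{m(\Pi_\phi)}$ for all $\phi$, and this number is nonzero if $\phi'=0$. In particular \eqref{eq:super} is always an equality. Applying \eqref{eq:endo} with $\phi^-=\phi_i$, we obtain
\[
\sum_\chi\big(1-\e_e(\phi_i)\chi(\s_i)\big)\,m(\pi(\phi,\chi))=0 .
\]
All terms are nonnegative. So $m(\pi(\phi,\chi))=0$ unless $\chi(\s_i)=\e_e(\phi_i)$ for every $i$. The one remaining member of the packet has multiplicity $\mu(\phi)$. This proves Theorem \ref{thm:tempered}, and Theorem \ref{thm:discrete} is a special case.
\end{proof}

\section{The metaplectic model}\label{sec:mp}

The relation between the Siegel Levi subgroup and the Grassmannian of $V$ used below goes back to Howe; see \cite{GG} for this method.

\begin{proof}[Proof of Theorem \ref{thm:mp}]
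By the definition of its parameter, $\sigma$ is the theta lift of an extension $\tilde\pi$ of $\pi=\pi(\phi,\chi)$ to $\OO(V)$. Since $\pi$ is tempered, the big theta lift of $\tilde\pi$ is irreducible (\cite[Theorem 8.1]{GS} and \cite{GT}). The group $\widetilde{\GL}_n$ acts on $C_c^\infty(V^n)$ by $g\varphi(v)=\chi_\psi(g)|\det g|^{n+1/2}\varphi(vg)$. Hence
\[
\Hom_{\widetilde{\GL}_n}(\sigma,\chi_\psi\cdot\eta\circ\det)=\Hom_{\OO(V)}(R,\tilde\pi),
\]
where $R$ is the space of $(\chi_\psi\cdot\eta\circ\det)$-coinvariants of $C_c^\infty(V^n)$.

Stratify $V^n=\Hom(F^n,V)$ by rank. A stratum of rank $j<n$ contributes no homology. Indeed, after Shapiro's lemma, the general linear group of the kernel acts by a character of absolute value $|\det|^{n+1/2\pm j}$, which is not trivial on its centre. So $R$ is the space of smooth functions on injective maps such that $\varphi(vg)=\eta(\det g)|\det g|^{-n-1/2}\varphi(v)$. We filter it by the orbits of $\OO(V)$ on the $n$-dimensional subspaces of $V$.

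Consider a subspace with radical $Y$ of dimension $j>0$. Its stabilizer lies in the parabolic subgroup $P$ fixing $Y$, and it contains $\GL(Y)$ and the unipotent radical of $P$. The corresponding subquotient of $R$ is thus induced from $P$. The centre of $\GL(Y)$ acts on the normalized inducing representation with real exponent
\[
j\big(n+\tfrac12\big)-\tfrac12j(2n-j)=\tfrac12j(j+1)>0 .
\]
Its exponents on the Jacquet module of $\tilde\pi$ for the opposite parabolic subgroup are nonpositive. By second adjointness, all Ext groups from this subquotient to $\tilde\pi$ vanish.

Only the nondegenerate subspaces remain, and we obtain
\[
\Hom_{\OO(V)}(R,\tilde\pi)=\bigoplus_{x}\Hom_{\OO(V_1)\times\OO(V_2)}\big(\tilde\pi,{\det}^e\otimes1\big),
\]
where $x$ runs over $\cX(\SO(V))/\SO(V)$. This space has dimension $m(\pi)$ if $\tilde\pi(-1)=(-1)^{en}$. Otherwise it is zero. In that case $m(\pi)=0$ as well, by Lemma \ref{lm:theta}, because only one extension of $\pi$ has a nonzero theta lift.
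\end{proof}

\end{document}
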